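\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\sO{\mathcal O}
\def\PT{\mathrm{PT}}

\begin{document}

\title[Growth of Gopakumar--Vafa invariants]{The growth of the Gopakumar--Vafa\\ invariants of the quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of Mixed-Spin-P fields has determined the structure of the Gromov--Witten potential of the quintic threefold in each fixed genus. It does not say how large the invariants are when the genus and the degree grow together.

In this paper, we prove that for infinitely many degrees $d$ some Gopakumar--Vafa invariant $n_{g,d}$ of the quintic exceeds $\exp(d^2/16)$ in absolute value. This is far above the size $\exp(cd^{3/2})$ predicted for their BPS index. We also prove an asymptotic formula for $n_{g,d}$ with $g$ proportional to $d^2$, in a range governed by the growth of that index. If the index is $\exp(o(d^2))$, the formula covers almost all $(g,d)$ below the Castelnuovo bound and gives the exact growth rate.
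\end{abstract}

\maketitle

\section{Introduction}

In \cite{CLLL}, Chang, Li, Li and Liu used Mixed-Spin-P fields to relate the GW invariants of the quintic threefold to FJRW invariants. By the vanishing theorem of \cite{CL}, only the FJRW invariants with insertion $2/5$ enter these relations. The method has since given the polynomial structure, the BCOV Feynman rule and the conifold gap \cite{CGL1,CGL2,CGYZ}. These theorems treat one genus at a time, and in genus $g$ they leave undetermined a number of initial values that grows linearly with $g$. So they do not control the invariants of large degree in all genera at once, which is what the counting of black holes asks for \cite{KKV,HKMT}. We prove a lower bound for these invariants (Theorem \ref{main}) and an asymptotic formula (Theorem \ref{asym}).

Throughout, $X$ is a smooth projective Calabi--Yau threefold with torsion free cohomology and $\mathrm{Pic}\,X=\ZZ H$, where $H$ is ample. We assume that $X$ satisfies the inequality of Bayer, Macr\`i and Toda in the form used in \cite{AFKPS}. For the quintic this is a theorem of C.~Li \cite{Li}. We put
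$$\kappa=H^3,\qquad \ell=\chi(\sO_X(H))>0,\qquad G_d=\frac{d^2}{2\kappa}+\frac d2,\qquad b_d=\lfloor G_d\rfloor .$$
For the quintic, $\kappa=\ell=5$. Let $n_{g,d}$ be the Gopakumar--Vafa (GV) invariant of genus $g$ and degree $d$. It vanishes for $g>b_d+1$, by the Castelnuovo bound of \cite{LR,AFKPS}. Let $\phi=(1+\sqrt5)/2$.

\begin{theo}\label{main}
We have
$$\limsup_{d\to\infty}\frac{1}{G_d}\log\max_g|n_{g,d}|\ \ge\ \beta_0:=\frac13\log\frac{7^7}{6^6\phi^2}=0.636\ldots .$$
In particular, for the quintic there are infinitely many $d$ such that $|n_{g,d}|>e^{d^2/16}$ for some $g$.
\end{theo}

To state the asymptotic formula, we recall the BPS index of \cite{KKV}.

\begin{defi}
The BPS index of degree $d$ and spin $m$, and its quadratic growth rate, are
$$\Omega(d,m)=\sum_g\binom{2g+2}{g+1+m}n_{g,d},\qquad
\gamma=\limsup_{d\to\infty}\frac{1}{G_d}\log^+\max_m|\Omega(d,m)|\in[0,\infty].$$
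\end{defi}

Black hole entropy predicts that $\log\max_m|\Omega(d,m)|$ has order $d^{3/2}$, and so that $\gamma=0$. If this is right, Theorem \ref{main} shows that the sum defining $\Omega(d,m)$ cancels by a factor exponential in $d^2$.

For $\mu\in\ZZ/\kappa$, let $h_\mu(y)$ be the generating series of DT invariants of sheaves of rank $0$ and first Chern class $H$, defined in \eqref{h}. We write $h_d$ for $h_{d\bmod\kappa}$, and put $\lambda_d=b_d-d+\ell$.

\begin{theo}\label{asym}
Suppose $\gamma<\infty$. Then every $h_\mu$ converges for $|y|<e^{-4\gamma}$. Fix $0<\rho<e^{-4\gamma}$. For large $d$, and all $g\ge1$ such that $\xi=(b_d+1-g)/(b_d-1+g)$ lies in $[0,\rho]$,
\begin{equation}\label{formula}
n_{g,d}=(-1)^{d+g-1}\binom{b_d+g-1}{2g-2}\Bigl(\lambda_d\,(1+\xi)\,h_d(\xi)+O(1)\Bigr).
\end{equation}
The implied constant depends only on $X$ and $\rho$.
\end{theo}

Since $\lambda_d\sim G_d$ and $h_0(0)=\ell$, finiteness of $\gamma$ alone implies that a positive proportion of the $n_{g,d}$ allowed by the Castelnuovo bound are non-zero. When $\gamma=0$ we get more.

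\begin{coro}\label{cor}
Let $X$ be the quintic, and suppose $\gamma=0$. Then the proportion of $g\in[0,b_d+1]$ with $n_{g,d}\neq0$ tends to $1$ as $d\to\infty$, and
$$\lim_{d\to\infty}\frac1{d^2}\log\max_g|n_{g,d}|=\frac{\log\phi}5=0.0962\ldots .$$
\end{coro}

For the quintic, Theorem \ref{main} is unconditional. The other two statements fall short of a full answer, because we prove neither $\gamma=0$ nor $\gamma<\infty$. We also give no lower bound of order $d^{3/2}$ for the logarithm of the index. By Corollary \ref{cor}, the constant $\beta_0$ is not expected to be sharp.

Our geometric input is Feyzbakhsh's wall-crossing formula in \cite{AFKPS}. The GV invariants of maximal genus were computed in \cite{KKV,LR,AFKPS}, and the idea that the $h_\mu$ govern the invariants near the Castelnuovo bound comes from \cite{AFKPS}. Alexandrov, Klemm and Pioline \cite{AKP} found numerically that the $h_\mu$ dominate well beyond the range of that formula, and attributed this to black rings. The $h_\mu$ are conjectured to be modular \cite{GSY}; we do not use this.

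The difficulty is that the wall-crossing formula involves the $h_\mu$ and the invariants of lower degree, and we have no bound for either. The new step is an argument of the type of Ostrowski's overconvergence theorem. If the GV invariants were small, the formula would continue $h_0$ analytically along a real segment, and would force it to vanish near the end of that segment.

\section{Stable pairs near the Castelnuovo bound}

In this section, we fix the generating series and recall the results of \cite{AFKPS} that we need.

\subsection{Generating series}
Let $\PT(d,m)$ be the stable pair invariant of degree $d$ and Euler characteristic $m$. In degree zero, $\PT(0,0)=1$ and the others vanish. We put
$$x(y)=-\frac{(1-y)^2}{y},\qquad P_d(x)=\sum_{g=0}^{b_d+1}n_{g,d}\,x^{g-1},\qquad Z_d(y)=\sum_m\PT(d,m)(-y)^m .$$
The GW/PT correspondence (\cite{PP} for the quintic, \cite{Pa} in general) reads
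\begin{equation}\label{GVPT}
\sum_{d\ge0}Z_d(y)Q^d=\exp\Bigl(\sum_{k,d\ge1}\frac1kP_d\bigl(x(y^k)\bigr)Q^{kd}\Bigr).
\end{equation}
If $\sum k_id_i=d$, then
\begin{equation}\label{super}
\sum G_{k_id_i}\le G_d\qquad\text{and}\qquad \sum k_ib_{d_i}\le b_d .
\end{equation}
Thus the functions
$$p_d(y)=y^{b_d}P_d(x(y))\qquad\text{and}\qquad z_d(y)=(-1)^dy^{b_d}Z_d(y)$$
are holomorphic on $|y|<1$. We have $z_0=1$.

\begin{lemm}\label{exp}
Let $0<|y|<1$, $\sigma\ge0$ and $B,s\ge1$. Suppose that
$$|P_d(x(y^k))|\le B^{kd}e^{\sigma G_{kd}}s^{kb_d}\qquad\text{for all }k,d\ge1 .$$
Then $|Z_d(y)|\le(2B)^de^{\sigma G_d}s^{b_d}$ for all $d\ge1$.
\end{lemm}

\begin{proof}
Expand \eqref{GVPT} and apply \eqref{super} to each monomial. This bounds $|Z_d(y)|$ by $B^de^{\sigma G_d}s^{b_d}$ times the coefficient of $Q^d$ in $\exp(\sum_{k,d}Q^{kd}/k)=\prod_d(1-Q^d)^{-1}$. That coefficient is the number of partitions of $d$, which is at most $2^d$.
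\end{proof}

\subsection{The wall-crossing formula}
Let $[d]\in H^4(X,\ZZ)$ be the class of degree $d$. For $t\in\ZZ$, let $J_d(t)$ be the DT invariant of $H$-stable sheaves with Chern character
$$\bigl(0,\ H,\ \tfrac12H^2+[d],\ \tfrac\kappa6+b_d-t\bigr).$$
Since $b_{d+\kappa}-b_d=d+\kappa$, tensoring with $\sO_X(H)$ gives $J_{d+\kappa}(t)=J_d(t)$. We define
\begin{equation}\label{h}
h_\mu(y)=(-1)^{\ell+1}\sum_{t\ge0}J_\mu(t)\,y^t,\qquad\mu\in\ZZ/\kappa .
\end{equation}

The following is taken from \cite{AFKPS}, with the charges relabeled. Part (2) is Theorem 1 there, restricted to $d\ge3\kappa$.

\begin{theo}[\cite{AFKPS}]\label{wall}
\begin{enumerate}
\item $\PT(d,m)=0$ for $m<-b_d$, and $n_{g,d}=0$ for $g>b_d+1$.
\item If $d\ge3\kappa$ and $m<-\frac{d^2}{3\kappa}-\frac{2d}3$, then
$$\PT(d,m)=\sum_{d',m'}(-1)^\chi\chi\cdot\PT(d',m')\,J_{d-d'}(t),$$
where $\chi=m-m'+d+d'-\ell$ and $t=b_{d-d'}+m-m'+d'$. The sum runs over the pairs with
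$$0\le d'\le d+\frac\kappa2+\frac{3\kappa m}{2d},\qquad m'\ge-b_{d'},\qquad t\ge0 .$$
\item $h_0(0)=\ell$. For the quintic no $h_\mu$ is zero: the first non-zero coefficients of $h_0$, $h_{\pm1}$ and $h_{\pm2}$ are $5$, $8625$ and $-1218500$.
\end{enumerate}
\end{theo}

We restate (2) as a congruence of power series. Let $\theta=y\,d/dy$, and put
\begin{gather*}
T_d=\Bigl\lfloor\frac{G_d-d}3\Bigr\rfloor,\qquad \lambda(d,d')=b_{d-d'}-d+\ell,\\
a(d,d')=b_d-b_{d-d'}-b_{d'}-d' .
\end{gather*}
Then $\lambda(d,0)=\lambda_d$ and $a(d,0)=0$. Since $G_d-G_{d-d'}-G_{d'}=d'(d-d')/\kappa$, we have
\begin{equation}\label{a}
a(d,d')\ge\frac{d'(d-d')}\kappa-d'-1 .
\end{equation}

\begin{lemm}\label{cong}
For all large $d$, we have in $\CC[[y]]$
$$z_d\equiv\sum_{0\le d'\le d/4}y^{a(d,d')}\,z_{d'}\bigl(\lambda(d,d')h_{d-d'}-\theta h_{d-d'}\bigr)\pmod{y^{T_d}} .$$
\end{lemm}

\begin{proof}
Let $0\le n<T_d$ and $m=n-b_d$. Then $m<n+1-G_d\le-\frac23G_d-\frac d3$, so Theorem \ref{wall}(2) applies. In each of its terms,
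$$\chi=t-\lambda(d,d'),\qquad n=t+a(d,d')+(m'+b_{d'}),$$
and $(-1)^{m+\chi}=(-1)^{m'+d+d'+\ell}$. Hence the coefficients of $y^n$ on the two sides agree, provided that the sum over $d'$ is taken up to
$$D_n=d+\frac\kappa2+\frac{3\kappa(n-b_d)}{2d}$$
in place of $d/4$. Using $G_d-1<b_d\le G_d$ and $n+1\le d^2/6\kappa$, we get
$$\frac{d-\kappa}4+\frac{3\kappa n}{2d}\le D_n\le\frac d2 .$$

It remains to see that $a(d,d')>n$ for every $d'$ lying in just one of the two ranges. If $d/4<d'\le d/2$, then \eqref{a} gives $a(d,d')\ge\frac{3d^2}{16\kappa}-\frac d2-1$, which exceeds $T_d$ for large $d$. If $D_n<d'\le d/4$, then $d'>(d-\kappa)/4$ and $n<d/6$. By \eqref{a}, again $a(d,d')>n$ for large $d$.
\end{proof}

\section{The lower bound}

Both theorems rest on the following proposition. It turns a bound for the $z_d$ on a disc into an analytic continuation of the $h_\mu$.

\begin{prop}\label{cont}
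Let $0<r<1$, and let $w$ be a nowhere zero holomorphic function on the closed disc $\Delta=\{|y|\le r\}$. Suppose that
\begin{enumerate}
\item[(i)] $r^6\max_\Delta|w|<1$;
\item[(ii)] for some $C$, we have $|z_d(y)|\le e^{Cd}|w(y)|^{G_d}$ for all $d\ge1$ and $y\in\Delta$.
\end{enumerate}
Let $U$ be the connected component containing $0$ of the open set
$$\{\,y:\ |y|<r,\ |y|\,|w(y)|^3<r\,\}.$$
Then every $h_\mu$ converges near $0$ and extends holomorphically to $U$. Further, for every compact $K\subset U$ there is $c>0$ such that, uniformly on $K$,
\begin{equation}\label{approx}
z_d=\lambda_dh_d-\theta h_d+O(e^{-cd}).
\end{equation}
\end{prop}

The proof is given in Section 5. We first deduce Theorem \ref{main}. For the rest of this section $r=\phi^{-2}$, so that
\begin{equation}\label{gold}
(1-r)^2=r\qquad\text{and}\qquad\frac{1+r}{1-r}=\sqrt5 .
\end{equation}

\begin{lemm}\label{small}
Let $\beta\ge0.6$, and suppose $|n_{g,d}|\le Ae^{\beta G_d}$ for some $A$ and all $g,d$. Then condition (ii) holds with $w(y)=e^\beta(1-y)^2$.
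\end{lemm}

\begin{proof}
Let $0<|y|\le r$. By \eqref{gold}, $|x(y)|\ge(1-|y|)^2/|y|\ge1$. For the same reason $|x(y^k)|\ge1$ for all $k\ge1$. Also
$$\frac{|x(y^k)|}{|x(y)|^k}=\frac{|1+y+\cdots+y^{k-1}|^2}{|1-y|^{2k-2}}\le\Bigl(\frac{1+r}{1-r}\Bigr)^{2k-2}=5^{k-1}.$$
Therefore
$$|P_d(x(y^k))|\le A(b_d+2)\,e^{\beta G_d}\,5^{(k-1)G_d}\,|x(y)|^{kb_d}.$$
Since $\log5\le3\beta$, we have $\beta+(k-1)\log5\le k^2\beta$ for every $k\ge1$. Applying this to the quadratic part of $G_d$, and using $\log 5<2$ for the linear part, we get
$$\bigl(\beta+(k-1)\log5\bigr)G_d\le\beta G_{kd}+kd .$$
Thus Lemma \ref{exp} applies with $\sigma=\beta$, $s=|x(y)|$ and a constant $B$ independent of $y$. It gives
$$|z_d(y)|\le(2B)^de^{\beta G_d}|1-y|^{2b_d}.$$
This extends to $y=0$ by continuity. As $0\le G_d-b_d<1$ and $|1-y|\ge1-r$, it implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the upper limit is smaller than $\beta_0$. Then there are $A$ and $\beta\in[0.6,\beta_0)$ such that $|n_{g,d}|\le Ae^{\beta G_d}$ for all $g$ and $d$. Let $w=e^\beta(1-y)^2$. Condition (ii) holds by Lemma \ref{small}. Condition (i) holds because $e^\beta<2$, $(1+r)^2<2$ and $r<1/2$.

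On $[0,1]$ the function $y(1-y)^6$ has maximum $6^6/7^7$, attained at $y=1/7$. Hence for real $y\in[0,r)$,
$$|y|\,|w(y)|^3\le e^{3\beta}\,\frac{6^6}{7^7}<e^{3\beta_0}\,\frac{6^6}{7^7}=r .$$
So $U$ contains the whole segment $[0,r)$.

By \eqref{gold}, $w(r)=e^\beta r<1$. We can therefore choose a small closed disc $K\subset U$, centered at a point of the segment near $r$, on which $|w|<1$. By (ii), $z_d\to0$ uniformly on $K$. Let $d$ tend to infinity through multiples of $\kappa$. Then \eqref{approx} gives $\lambda_dh_0-\theta h_0\to0$ on $K$. Since $\lambda_d\to\infty$, the function $h_0$ vanishes on $K$. As $U$ is connected, $h_0$ vanishes on $U$. This contradicts $h_0(0)=\ell>0$.

For the quintic, $G_d>d^2/10$ and $\beta_0/10>1/16$. This gives the last assertion.
\end{proof}

\section{The asymptotics when $\gamma$ is finite}

In this section we assume $\gamma<\infty$. We first approximate $p_d$, and then extract its coefficients in the variable $x$.

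\begin{lemm}\label{conn}
Every $h_\mu$ converges for $|y|<e^{-4\gamma}$. For each $0<\rho<e^{-4\gamma}$ there is $c>0$ such that, uniformly on $|y|\le\rho$,
$$(-1)^dp_d=\lambda_dh_d-\theta h_d+O(e^{-cd}).$$
\end{lemm}

\begin{proof}
Choose $\gamma'>\gamma$ with $\rho<e^{-4\gamma'}$, and put $r=e^{-\gamma'}$. There is an $A$ with $|\Omega(d,m)|\le Ae^{\gamma'G_d}$ for all $d$ and $m$. By the definition of the index, $x^2P_d(x)=\sum_m\Omega(d,m)(-y)^m$, where $|m|\le b_d+2$. Thus
$$p_d(y)=(1-y)^{-4}\sum_m(-1)^m\Omega(d,m)\,y^{m+b_d+2},$$
and $|p_d(y)|\le A(1-r)^{-5}e^{\gamma'G_d}$ for $|y|\le r$. By Lemma \ref{exp} with $s=1/|y|$, condition (ii) of Proposition \ref{cont} holds for the constant function $w=e^{\gamma'}$. So does (i), and $U$ is the disc $|y|<e^{-4\gamma'}$. This proves the convergence of the $h_\mu$, and proves \eqref{approx} on $|y|\le\rho$. In particular, $|z_d|\le Cd^2$ there for some $C\ge1$ and all $d\ge1$.

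It remains to compare $(-1)^dp_d$ with $z_d$. We take the logarithm of \eqref{GVPT} and apply M\"obius inversion in $k$. This writes $P_d(x(y))$ as a sum, over $k\ge1$ and ordered tuples $(d_1,\ldots,d_l)$ of positive integers with $k\sum d_i=d$, of the products $\prod_iZ_{d_i}(y^k)$ with coefficients of absolute value at most $1$. The term with $k=l=1$ is $Z_d(y)$. After multiplying by $y^{b_d}$, each term is bounded on $|y|\le\rho$ by
$$\rho^{\,E}\prod_i(Cd_i^2),\qquad E=b_d-k\sum_ib_{d_i}\ \ge\ \frac{d^2-k\sum d_i^2}{2\kappa}-1 .$$

If all $d_i\le d/2$, then $E\ge d^2/4\kappa-1$. There are at most $d\,2^d$ such terms, and in each the product is at most $(4C)^d$.

Otherwise $k=1$, and one $d_i$ equals $d-d'$ with $d'<d/2$. Then $E\ge dd'/2\kappa-1$. For given $d'\ge1$ there are at most $(d'+1)2^{d'}$ such terms, and in each the product is at most $Cd^2(4C)^{d'}$.

Summing these bounds gives $(-1)^dp_d-z_d=O(e^{-cd})$ for some $c>0$.
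\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
The invariant $n_{g,d}$ is the coefficient of $x^{-1}$ in $x^{-g}P_d(x)$. A small circle around $y=0$ maps to a large loop in the $x$-plane with the opposite orientation, and $dx=(1-y^2)y^{-2}dy$. Hence
\begin{equation}\label{coef}
n_{g,d}=(-1)^{g-1}\,[y^j]\ (1+y)\,p_d(y)\,(1-y)^{1-2g},\qquad j=b_d+1-g .
\end{equation}
Let $M=b_d+g-1$. Then $\xi=j/M$ and $M-j=2g-2$. Choose $\rho<\rho'<e^{-4\gamma}$. By Lemma \ref{conn}, the function $f=(1+y)p_d$ is $O(d^2)$ on $|y|\le\rho'$, and
$$f(\xi)=(-1)^d\lambda_d(1+\xi)h_d(\xi)+O(1).$$
Since $M\ge b_d$, we have $d^2/M=O(1)$. Applying Lemma \ref{binom} of the Appendix to \eqref{coef}, we obtain \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{asym} and Theorem \ref{wall}(3), the five functions $h_\mu$ are holomorphic on the unit disc and not identically zero. For each $\rho<1$ they have finitely many zeros in $[0,\rho]$. If $\xi\le\rho$ stays a fixed distance away from these zeros, then for large $d$ the first term in the bracket of \eqref{formula} has order $d^2$, and so $n_{g,d}\ne0$. Now
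$$\xi=\frac{1-u}{1+u}+O(d^{-2}),\qquad u=\frac g{G_d}.$$
Letting $\rho$ tend to $1$ and the distance tend to $0$ proves the first assertion.

For the same $g$, Stirling's formula gives $\log|n_{g,d}|=G_d\,S(u)+o(d^2)$, where
$$S(u)=(1+u)\log(1+u)-2u\log(2u)-(1-u)\log(1-u).$$
We have $S(1/\sqrt5)=2\log\phi$. Taking $u$ close to $1/\sqrt5$, with $\xi$ away from the zeros, we see that the lower limit of $G_d^{-1}\log\max_g|n_{g,d}|$ is at least $2\log\phi$.

For the upper bound, apply Cauchy's estimate to \eqref{coef} on the circle $|y|=\phi^{-2}$. There $p_d=O(d^2)$ by Lemma \ref{conn}, and $|1-y|^{-2}\le\phi^2$ by \eqref{gold}. Hence
$$|n_{g,d}|=O\bigl(d^2\phi^{2g}\phi^{2j}\bigr)=O\bigl(d^2\phi^{2G_d}\bigr)$$
uniformly in $g$. As $G_d\sim d^2/10$, this proves the corollary.
\end{proof}

\section{Proof of Proposition \ref{cont}}

We treat the $2\kappa$ series $h_\mu$ and $\theta h_\mu$ as independent unknowns, and solve for them from $2\kappa$ consecutive congruences of Lemma \ref{cong}. All constants below are independent of $d$, which is assumed large.

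For $v=(v_\mu,v'_\mu)_{\mu\in\ZZ/\kappa}\in\CC^{2\kappa}$, define
$$L_d(y)\,v=\sum_{0\le d'\le d/4}y^{a(d,d')}z_{d'}(y)\bigl(\lambda(d,d')\,v_{d-d'}-v'_{d-d'}\bigr),$$
with the indices of $v$ read modulo $\kappa$. This is a linear form whose coefficients are holomorphic on $\Delta$.

\begin{lemm}\label{lin}
There is $c_1>0$ such that, uniformly on $\Delta$,
$$L_d\,v=\lambda_dv_d-v'_d+O(e^{-c_1d}|v|).$$
The matrix $M_d(y)$ with rows $L_d,L_{d+1},\ldots,L_{d+2\kappa-1}$ is invertible on $\Delta$, and the norm of its inverse is $O(d)$.
\end{lemm}

\begin{proof}
Let $W=\max(1,\max_\Delta|w|)$. By (i), $\vartheta=rW^{1/6}<1$. For $1\le d'\le d/4$ we have $d-d'\ge3d'$, and so
$$G_{d'}\le\frac{d'(d-d')}{6\kappa}+\frac{d'}2 .$$
By \eqref{a} and (ii), on $\Delta$,
$$|y^{a(d,d')}z_{d'}|\le r^{-1}\Bigl(\frac{e^CW^{1/2}}r\Bigr)^{d'}\vartheta^{\,d'(d-d')/\kappa}\le r^{-1}\bigl(C_1\vartheta^{\,3d/4\kappa}\bigr)^{d'},$$
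where $C_1=e^CW^{1/2}/r$. As $\lambda(d,d')=O(d^2)$, summing over $d'\ge1$ gives the first assertion.

If we keep only the terms with $d'=0$, the matrix $M_d$ splits into the $\kappa$ blocks
$$\begin{pmatrix}\lambda_i&-1\\ \lambda_{i+\kappa}&-1\end{pmatrix},\qquad d\le i<d+\kappa .$$
Such a block has determinant $\lambda_{i+\kappa}-\lambda_i=i$ and entries $O(d^2)$, so its inverse has norm $O(d)$. The remaining terms are exponentially small, which proves the second assertion.
\end{proof}

We now define a holomorphic map $V_d:\Delta\to\CC^{2\kappa}$ by
$$V_d=M_d^{-1}\,(z_d,z_{d+1},\ldots,z_{d+2\kappa-1})^t .$$
The function $|w|$ is bounded above and away from zero, and $G_{d+i}-G_d=O(d)$ for $0\le i\le2\kappa$. So (ii) and Lemma \ref{lin} give
\begin{equation}\label{Vbound}
|V_{d+1}-V_d|\le e^{C_2d}\,|w|^{G_d}\qquad\text{on }\Delta .
\end{equation}

Let $V=(h_\mu,\theta h_\mu)_\mu$, regarded as a vector of formal power series. The sequence $T_d$ is non-decreasing for large $d$. So by Lemma \ref{cong},
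$$M_dV\equiv(z_d,\ldots,z_{d+2\kappa-1})^t\pmod{y^{T_d}} .$$
Since $M_d(0)$ is invertible, it follows that
\begin{equation}\label{Vcong}
V_d\equiv V\pmod{y^{T_d}} .
\end{equation}
In particular, $V_{d+1}-V_d$ vanishes to order at least $T_d$ at $0$.

Choose a branch of $\log w$ on $\Delta$. Then $y^{-T_d}w^{-G_d}(V_{d+1}-V_d)$ is holomorphic on $\Delta$, and by \eqref{Vbound} it is bounded by $e^{C_2d}r^{-T_d}$ on the boundary. Using the maximum principle and $G_d-3T_d=O(d)$, we obtain on $\Delta$
$$|V_{d+1}-V_d|\le e^{C_2d}\,|w|^{G_d}\Bigl(\frac{|y|}r\Bigr)^{T_d}\le e^{C_3d}\Bigl(\frac{|y|\,|w|^3}r\Bigr)^{T_d}.$$

On a compact set $K\subset U$, the last bracket is bounded by a constant less than $1$, while $T_d\sim d^2/6\kappa$. Therefore $V_d$ converges on $U$ to a holomorphic map $V_\infty$, and
$$V_d-V_\infty=O(e^{-c_2d^2})\qquad\text{on }K$$
for some $c_2>0$. By \eqref{Vcong}, the Taylor series of $V_\infty$ at $0$ is $V$. Thus each $h_\mu$ converges near $0$ and extends to $U$. As $U$ is connected, $V_\infty=(h_\mu,\theta h_\mu)_\mu$ on all of $U$.

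Finally, $z_d=L_dV_d$ by the definition of $V_d$. By Lemma \ref{lin}, on $K$ we have
$$z_d=L_dV_\infty+O(d^2e^{-c_2d^2})=\lambda_dh_d-\theta h_d+O(e^{-cd})$$
for some $c>0$. This proves Proposition \ref{cont}. \qed

\section{Appendix}

We prove the coefficient estimate used in Section 4.

\begin{lemm}\label{binom}
Let $0<\rho<\rho'<1$, and let $f$ be holomorphic on $|y|\le\rho'$ with $|f|\le B$. Let $j\ge0$ and $M\ge1$ be integers with $\xi=j/M\le\rho$. Then
$$[y^j]\ f(y)(1-y)^{j-M-1}=\binom Mj\bigl(f(\xi)+O(B/M)\bigr),$$
where the implied constant depends only on $\rho$ and $\rho'$.
\end{lemm}

\begin{proof}
Write $f=\sum f_ty^t$, so that $|f_t|\le B\rho'^{-t}$. Put $\xi_i=(j-i)/(M-i)$ for $0\le i\le j$, and $\xi_i=0$ for $i>j$. The left-hand side equals
$$\sum_{t=0}^jf_t\binom{M-t}{j-t}=\binom Mj\sum_{t\ge0}f_t\,\xi_0\xi_1\cdots\xi_{t-1}.$$
For $i\le j$ we have $\xi-\xi_i=\frac iM\cdot\frac{M-j}{M-i}$. For $i>j$ we have $\xi-\xi_i=j/M$. In both cases $0\le\xi-\xi_i\le i/M$ and $0\le\xi_i\le\rho$. Replacing one factor at a time gives
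$$|\xi^t-\xi_0\cdots\xi_{t-1}|\le\frac{t^2\rho^{t-1}}M .$$
The lemma follows, because $\sum_tt^2\rho^{t-1}\rho'^{-t}$ converges.
\end{proof}

\end{document}
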